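\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem*{prob}{Problem}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\DeclareMathOperator{\td}{\mathbf{td}}

\title{Tight Bounds for Computing Treedepth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Reidl, Rossmanith, S\'anchez Villaamil and Sikdar showed how to decide
whether an $n$-vertex graph has treedepth at most~$t$ in time
$2^{4wt}(wt)^{O(w)}\cdot n$, given a tree decomposition of width~$w$, and in
time $2^{O(t^2)}\cdot n$ without one. We improve these bounds to
$2^{(w+1)t}(wt)^{O(w)}\cdot n$ and $2^{t^2/4+o(t^2)}\cdot n$, and we prove
that little more is possible. Under the Strong Exponential Time Hypothesis,
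the coefficient $w+1$ is optimal up to an additive constant. Under the
Exponential Time Hypothesis, there is no algorithm with running time
$2^{o(t^2)}\cdot n^{O(1)}$ or $f(w)\cdot n^{o(w^2)}$, and both of these bounds
are tight. In particular, the open question whether treedepth can be computed
in single-exponential parameterized time has a negative answer unless that
hypothesis fails.
\end{abstract}

\section{Introduction}

Treedepth measures how many rounds it takes to destroy a graph if, in each
round, one vertex is deleted from every component. It was studied as
elimination tree height by Pothen~\cite{Pot88} and as vertex ranking number by
Bodlaender et al.~\cite{BDJ98}. It owes its present name to Ne\v{s}et\v{r}il
and Ossona de Mendez, in whose theory of sparse graphs it is a basic building
block~\cite{NOdM12}.

The \textsc{Treedepth} problem asks whether a given $n$-vertex graph~$G$
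satisfies $\td(G)\le t$. It can be solved in linear time on
trees~\cite{Sch89} and in time $O(1.9602^n)$ in general~\cite{FGP15}. It is
NP-hard~\cite{Pot88}, also on chordal graphs~\cite{DN06} and, under Turing
reductions, on subcubic planar graphs~\cite{Kuh26}. Bonnet, Neuen and
Soko\l owski~\cite{BNS25} showed that it needs time $2^{\Omega(n)}$ under the
Exponential Time Hypothesis (ETH).

The fastest known parameterized algorithm is that of Reidl, Rossmanith,
S\'anchez Villaamil and Sikdar~\cite{RRSS14}. Given a tree decomposition of
width~$w$, it runs in time $O(2^{4wt+3w\log wt}\cdot wt\cdot n)$. This yields
time $n^{O(w^2)}$ on graphs of treewidth~$w$. Together with a
$5$-approximation of treewidth it also yields time $2^{O(t^2)}\cdot n$, with
an exponent of about $20t^2$. Nadara, Pilipczuk and Smulewicz~\cite{NPS22}
reduced the space to a polynomial, again with a factor $2^{O(t^2)}$ in the
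running time. On the other side, the reduction in~\cite{BNS25} excludes only
time $2^{o(t)}\cdot n^{O(1)}$, and its authors single out the following
question.

\begin{prob}
Can \textsc{Treedepth} be solved in time $2^{O(t)}\cdot n^{O(1)}$?
\end{prob}

We close the gap between these bounds. First we give two faster deterministic
algorithms, both of which construct a decomposition if one exists.
\begin{itemize}
\item Given a tree decomposition of width~$w$, \textsc{Treedepth} can be
  solved in time $2^{(w+1)t}(wt)^{O(w)}\cdot n$ (Theorem~\ref{thm:dp}).
\item Given only the graph, it can be solved in time
  $2^{t^2/4+O(t^{3/2}\log t)}\cdot n$ (Theorem~\ref{thm:fast}).
\end{itemize}
We then prove lower bounds, which hold even if a path decomposition of
width~$w$ is supplied.
\begin{itemize}
\item There is an absolute constant $C_0$ such that, under the Strong
  Exponential Time Hypothesis (SETH), time $O(2^{(w-C_0-\alpha)t}n^\alpha)$ is
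  impossible for all fixed integers $\alpha\ge1$ and $w\ge C_0+\alpha$
  (Theorem~\ref{thm:seth}). Thus the coefficient $w+1$ above is optimal up to
  an additive constant.
\item Under ETH, the exponent $wt$ is optimal up to a constant factor
  throughout the range $w\le t$ (Theorem~\ref{thm:eth}). Time
  $2^{o(t^2)}\cdot n^{o(t)}$ is impossible, which answers the problem above.
  So is time $f(w)\cdot n^{o(w^2)}$, and hence \textsc{Treedepth} is not
  fixed-parameter tractable with respect to treewidth or pathwidth
  (Corollary~\ref{cor:eth}).
\end{itemize}

Both directions rest on the observation that one vertex of a separator can
transmit about $t$ bits, namely the set of ranks that are visible from it.
These sets are the critical lists used for ranking trees~\cite{Sch89}. Like
the algorithm of~\cite{BDJ98}, ours works with rankings. It uses fast subset
convolution~\cite{BHKK07} at join nodes, as in~\cite{vRBR09}, and a variant of
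Bodlaender's contraction scheme~\cite{Bod96}, which was applied to treedepth
in~\cite{NPS22}. In the lower bounds, a number is encoded by the position at
which a long path is cut. Heavy, well-connected gadgets that force a
decomposition to begin by cutting the links between them appear
in~\cite{BNS25,Kuh26}. We need a version that has constant pathwidth and
enforces a prescribed hierarchy of cuts exactly. The grid layout in the SETH
reduction follows Lokshtanov, Marx and Saurabh~\cite{LMS18}, and Bene\v{s}
networks~\cite{Ben64} have been used for ETH lower bounds by Curticapean,
D\"oring, Neuen and Wang~\cite{CDNW25}.

\section{Preliminaries}

We write $[k]=\{1,\dots,k\}$, and logarithms are binary. For a vertex set $A$
we denote by $N(A)$ the set of its neighbors outside~$A$. A vertex set is
\emph{connected} if it induces a connected graph. For a matching~$L$, the graph
$G/L$ arises by contracting the edges of~$L$. We assume $w\ge1$ and $t\ge2$.

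\subsection{Forests}

Forests are rooted, and no node is its own ancestor. The \emph{root path}
of~$x$ consists of $x$ and its ancestors, and the \emph{depth} of~$x$ is the
size of its root path. The \emph{height} of a forest is the largest depth. Two
nodes are \emph{comparable} if one lies on the root path of the other, and a
\emph{chain} is a set of pairwise comparable nodes. We write $T_x$ for the
subtree of $T$ rooted at~$x$.

\subsection{Treedepth and Treewidth}

A \emph{treedepth decomposition} of $G$ is a forest on $V(G)$ in which adjacent
vertices of $G$ are comparable, and $\td(G)$ is the least height of such a
forest. It is \emph{nice} if every subtree $T_x$ is connected in~$G$.

Given $c\colon V(G)\to[t]$, an \emph{$i$-component} is a component of the
subgraph induced by the vertices $x$ of \emph{rank} $c(x)\le i$. The map $c$ is
a \emph{$t$-ranking} if, for all~$i$, every $i$-component contains at most one
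vertex of rank~$i$. We use the following standard
facts~\cite{NOdM12,RRSS14}.
\begin{enumerate}
\item\label{f:conn} In a treedepth decomposition, every connected set contains
  an ancestor of all its other vertices. Hence a connected set that avoids the
  root path of~$x$ and contains a vertex comparable with~$x$ consists of
  descendants of~$x$.
\item\label{f:nice} A treedepth decomposition can be made nice in polynomial
  time without creating new ancestor--descendant pairs.
\item\label{f:rank} A treedepth decomposition of height at most $t$ gives the
  $t$-ranking $c(x)=t+1-\mathrm{depth}(x)$. Conversely, a $t$-ranking gives a
  decomposition with $\mathrm{depth}(x)\le t+1-c(x)$. Both conversions take
  time $t^{O(1)}n$.
\item\label{f:path} A path has treedepth at most $i$ if and only if it has at
  most $2^i-1$ vertices.
\item\label{f:sparse} Treedepth is minor-monotone. A nonempty graph of
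  treedepth at most $t$ has at most $tn$ edges and at most $2^tn$ cliques,
  including the empty one.
\end{enumerate}
For tree and path decompositions we refer to~\cite{CFK15}. A tree decomposition
of width~$w$, which we assume to have $O(n)$ bags, can be turned in time
$w^{O(1)}n$ into a nice one with $O(wn)$ leaf, introduce, forget and join
nodes. A graph of treewidth $w$ has treedepth $O(w\log n)$. An ordering of the
nodes of a multigraph has \emph{cutwidth} at most $\gamma$ if at most $\gamma$
edges join each prefix to the remaining nodes.

\subsection{Algorithmic Tools and Hypotheses}

\begin{proposition}[Subset convolution~\cite{BHKK07}]\label{prop:conv}
Given two families $\mathcal A_1,\mathcal A_2$ of subsets of a $u$-element set,
the family $\{M_1\cup M_2 : M_j\in\mathcal A_j,\ M_1\cap M_2=\emptyset\}$ can
be computed in time $2^uu^{O(1)}$.
\end{proposition}

A CNF formula is \emph{sparse} if every clause has at most three literals and
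every variable occurs at most three times. By the sparsification lemma and the
usual copying of variables, ETH implies that for some $\delta>0$ the
satisfiability of sparse formulas with $m$ clauses cannot be decided in time
$O(2^{\delta m})$~\cite{IPZ01}. SETH implies that for no $\varepsilon>0$ can
the satisfiability of CNF formulas with $\nu$ variables and $m$ clauses be
decided in time $2^{(1-\varepsilon)\nu}(\nu m)^{O(1)}$~\cite{IP01}.

\section{Dynamic Programming Algorithm}\label{sec:dp}

We split the information about a partial solution into a skeleton, for which
there are few possibilities, and a set of marks, which behaves well under
joins.

\subsection{Main Algorithm}

\begin{definition}[Signature]
A \emph{part} of $G$ is a pair $(A,X)$ of disjoint vertex sets with
$N(A)\subseteq X$. Let $c$ be a $t$-ranking of $G[A\cup X]$, and let $P_i$ be
the partition of $\{x\in X: c(x)\le i\}$ given by the $i$-components. The
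\emph{skeleton} of $c$ is $\sigma=(c|_X,P_1,\dots,P_t)$. A \emph{slot} of
$\sigma$ at \emph{level} $i$ is a pair $(i,B)$ with $B\in P_i$. It is
\emph{marked} if the $i$-component containing $B$ has a vertex of $A$ of
rank~$i$. The \emph{signature} of $c$ is $(\sigma,M)$, where $M$ is the set of
marked slots. The \emph{table} of the part is the set of all these signatures.
\end{definition}

The table of $(\emptyset,X)$ is found by trying all maps $X\to[t]$. Other
tables are built by three operations.

\emph{Forgetting} a vertex $x\in X$ with $N(x)\subseteq A\cup X$ leads to the
part $(A\cup\{x\},X\setminus\{x\})$. In every signature we mark the slot at
level $c(x)$ that contains~$x$, delete $x$, and drop the slots that become
empty.

\emph{Introducing} a vertex $x\notin A\cup X$ leads to $(A,X\cup\{x\})$. For
every signature and every choice of $c(x)$ we form a new skeleton: for each
$i\ge c(x)$, merge $\{x\}$ with all blocks of $P_i$ that contain a neighbor
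of~$x$.

\emph{Joining} parts $(A_1,X)$ and $(A_2,X)$ with $A_1\cap A_2=\emptyset$ leads
to $(A_1\cup A_2,X)$. For every two signatures with the same ranks on~$X$ we
form a new skeleton by taking, at each level, the finest common coarsening of
the two partitions.

In the last two operations every old slot $(i,B')$ \emph{projects} to the new
slot $(i,B)$ with $B'\subseteq B$. The \emph{load} of $(i,B)$ is the number of
marked old slots that project to it, counted in both signatures for a join,
plus the number of vertices of rank $i$ in~$B$. We keep the result if all loads
are at most one, and we mark the projections of the marked slots.

The algorithm applies these operations along a nice tree decomposition, where
$X$ is the current bag and $A$ is the set of vertices forgotten below it. It
accepts if the last table is nonempty.

\subsection{Correctness}

\begin{lemma}\label{lem:correct}
Let $c$ assign ranks to the vertices of the new part of an operation, and
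suppose that it restricts to a ranking on each old part. The operation keeps
the result obtained from the signatures of these restrictions if and only if
$c$ is a ranking, and the result is then the signature of~$c$.
\end{lemma}
\begin{proof}
Forgetting changes neither the graph nor the ranking, and $x$ becomes a vertex
of $A$ of rank $c(x)$. For the other operations, note that an introduced vertex
has no neighbor in~$A$, and that no edge joins $A_1$ to~$A_2$. So an
$i$-component that avoids the new set~$X$ is an $i$-component of an old part,
and the other $i$-components correspond to the new slots at level~$i$. Each
marked old slot stands for exactly one vertex of rank $i$ outside~$X$, and
these vertices are distinct. Hence the load of a slot is the number of vertices
of rank $i$ in its component.
\end{proof}

Rankings restrict to rankings of induced subgraphs, so by induction all tables
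are computed correctly.

\subsection{Running Time}

\begin{lemma}\label{lem:time}
For $|X|\le b$ there are at most $(bt^2)^b$ skeletons, each with at most $bt$
slots. If all skeletons involved have at most $u\le bt$ slots, then an
operation takes time $2^u(bt)^{O(b)}$.
\end{lemma}
\begin{proof}
Blocks only grow and merge as $i$ increases. So there is a forest on~$X$ with
edge labels in $[t]$ whose edges of label at most $i$ generate~$P_i$. A
skeleton is thus determined by a rank, a parent (or none) and a label for every
vertex. This gives the first statement, and it gives the time bound for
forgetting and introducing.

For a join, fix the two old skeletons $\sigma_1,\sigma_2$. They determine the
new one. Let $\mathcal A_j$ consist of the projections of those sets~$M$ for
which $(\sigma_j,M)$ is in the $j$th table, the projection is injective on~$M$,
and no slot $(i,B)$ in its image has a vertex of rank $i$ in~$B$. The mark sets
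to be kept are exactly the disjoint unions of a member of $\mathcal A_1$ and a
member of~$\mathcal A_2$. Now apply Proposition~\ref{prop:conv}.
\end{proof}

A ranking is recovered by tracing a signature back through the tables. At a
join we try all pairs of skeletons and all ways of splitting the mark set,
which takes the same time. With $b=w+1$ we obtain our first theorem.

\begin{theorem}\label{thm:dp}
Given an $n$-vertex graph $G$, a tree decomposition of width~$w$ and an
integer~$t$, one can find a treedepth decomposition of height at most~$t$, or
determine that there is none, in time $2^{(w+1)t}(wt)^{O(w)}\cdot n$.
\end{theorem}

\section{Fast Algorithm}\label{sec:fast}

We now run the algorithm along a treedepth decomposition of height $t+1$. If
$X$ is a root path with $j$ vertices, then the graph below it has treedepth at
most $t+1-j$. The next lemma shows that few marks are needed above that level.

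\begin{lemma}\label{lem:exchange}
Order $V(G)$ linearly, and let $c$ be the $t$-ranking of $G$ whose sequence of
ranks is lexicographically largest. Let $(A,X)$ be a part such that all of $X$
precedes all of~$A$ and $\td(G[A])\le s$. Then the signature of $c|_{A\cup X}$
has at most $3|X|\sqrt t$ marks at levels above~$s$.
\end{lemma}
\begin{proof}
Let $C_v$ be the $c(v)$-component of $G$ containing~$v$, and let
$Y_v=C_v\cap X$. Call $v$ \emph{high} if $v\in A$, $c(v)>s$ and
$Y_v\neq\emptyset$. Distinct marks above level $s$ come from distinct high
vertices, so we count those.

We claim that for each nonempty $Y$, fewer than $m=|Y|$ high vertices have
$Y_v=Y$. Suppose that $v_1,\dots,v_m$ do. Their ranks are distinct, say
$i_1>\dots>i_m>s$, and all vertices of $Y$ have rank below~$i_m$. Let
$C=C_{v_1}$. Define $c'$ by giving the ranks $i_1,\dots,i_m$ to the vertices
of~$Y$, using an $s$-ranking on $A\cap C$, and keeping all other ranks. Then
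$c'$ is lexicographically larger than~$c$. We obtain a contradiction by showing
that it is a ranking.

All ranks in $C$ are still at most~$i_1$ and all ranks in $N(C)$ are larger, so
it suffices to consider an $i$-component $K\subseteq C$ of~$c'$. Let
$O=C\setminus(A\cup Y)$. No edge joins $O$ to~$A$. If $K$ avoids $Y$, then it
lies in $O$ or in $A\cap C$, and it has at most one vertex of rank~$i$.
Otherwise $i\ge i_m>s$, so no vertex of $A\cap C$ has new rank~$i$, and $Y$
lies in a single $i$-component $K_0$ of~$c$. Every vertex of $K\cap O$ reaches
$Y$ through $K\cap O$ and therefore lies in~$K_0$. Hence at most one vertex of
$K\cap O$ has rank~$i$. If a vertex of $Y$ has new rank~$i$, then $i=i_j$ for
some~$j$. In that case the only vertex of old rank $i$ in $K_0$ is
$v_j\notin O$. This proves the claim.

The nonempty sets $Y_v$ form a laminar family on~$X$, which has at most $2|X|$
members. By the claim, at most $2|X|\sqrt t$ high vertices have
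$|Y_v|\le\sqrt t$. Among the members larger than $\sqrt t$, at most
$|X|/\sqrt t$ are minimal, and each of these is contained in $C_v$ for at most
$t$ vertices~$v$. This accounts for at most $|X|\sqrt t$ further high vertices.
\end{proof}

\begin{lemma}\label{lem:compress}
Given $G$, a matching $L$, and a treedepth decomposition $F$ of $G/L$ of height
at most $t+1$, one can find a $t$-ranking of~$G$, or determine that there is
none, in time
$2^{O(t^{3/2}\log t)}\bigl(2^{t^2/4}n+2^{t^2}|L|\bigr)$.
\end{lemma}
\begin{proof}
Order $V(G)$ by depth in~$F$, and process each tree of $F$ from the leaves up.
At a node $x$ of depth~$j$, let $X$ be the set of at most $2j$ vertices of $G$
represented on its root path. Start with the table of $(\emptyset,X)$. For each
child~$y$, take the last table computed at~$y$, forget the one or two vertices
of~$y$ (the later one first), and join the result with the current table. Call
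a subtree \emph{plain} if it has no contracted node. We handle the children
with plain subtrees first.

The two vertices of a contracted node are adjacent, so a skeleton on $X$ has at
most $j$ slots per level. If $A$ is a union of plain subtrees below~$x$, then
$\td(G[A])\le s:=t+1-j$. In the table of such a part $(A,X)$ we discard all
signatures with more than $3|X|\sqrt t$ marks above level~$s$. By
Lemmas~\ref{lem:correct} and~\ref{lem:exchange}, the signatures of the
lexicographically largest ranking survive, so the answer stays correct.

There are now $2^{O(t^{3/2}\log t)}$ choices for a skeleton together with its
marks above level~$s$, and at most $js\le(t+1)^2/4$ slots at the other levels.
In a join we try all pairs of such choices and use
Proposition~\ref{prop:conv} on the other slots only. So an operation that
involves only plain subtrees takes time $2^{t^2/4+O(t^{3/2}\log t)}$. There
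are $O(t|L|)$ other operations, and to these we apply Lemma~\ref{lem:time} with
at most $t(t+1)$ slots.
\end{proof}

Iterative compression would now give a running time quadratic in~$n$. To make
it linear we contract a large matching, as in~\cite{Bod96,NPS22}. Undoing all
contractions at once could double the height, so we undo them one depth at a
time.

\begin{theorem}\label{thm:fast}
Given an $n$-vertex graph $G$ and an integer~$t$, one can find a treedepth
decomposition of height at most~$t$, or determine that there is none, in time
$2^{t^2/4+O(t^{3/2}\log t)}\cdot n$.
\end{theorem}
\begin{proof}
Edgeless graphs are trivial, and we reject if there are more than $tn$ edges.
From every class of vertices with the same open neighborhood keep at most
$t+1$, and call the resulting graph~$G_1$. This takes linear time by partition
refinement, and the classes of $G_1$ have size at most $t+1$. A $t$-ranking of
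$G_1$ extends to~$G$ one vertex at a time. Indeed, a deleted vertex has two
kept twins of the same rank~$i$. All its neighbors therefore have rank
above~$i$, and it can be given rank~$i$.

Let $L$ be a maximal matching of $G_1$ and let $U$ be its vertex set. If
$\td(G_1)\le t$, then
\begin{equation}\label{eq:matching}
|V(G_1)|\le (t+1)(2^t+1)|U|.
\end{equation}
To see this, go through the independent set $V(G_1)\setminus U$. Whenever a
vertex has two nonadjacent neighbors, join two such neighbors by an edge. The
resulting graph on $U$ is a minor of~$G_1$. By Fact~\ref{f:sparse}, at most
$t|U|$ vertices add an edge. The neighborhood of each other vertex is one of at
most $2^t|U|$ cliques, and each clique occurs at most $t+1$ times. This
proves~\eqref{eq:matching}, and we reject if it fails.

Recursively find a decomposition of $G_1/L$ of height at most~$t$. Then repeat
the following step $t^3$ times. Choose the depth that holds the most contracted
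nodes, replace each of these nodes by its two vertices, one above the other,
and remove the corresponding edges from~$L$. This gives a decomposition of the
new graph $G_1/L$ of height at most $t+1$. Reduce the height to~$t$ by applying
Lemma~\ref{lem:compress} to this graph and the empty matching.

Each step multiplies $|L|$ by at most $1-1/t$, so in the end
$|L|\le e^{-t^2}n$. We finish by applying Lemma~\ref{lem:compress} to $G_1$
and~$L$. All graphs considered are minors of~$G$, so any failure shows that
$\td(G)>t$. The work outside the recursive call is
$2^{t^2/4+O(t^{3/2}\log t)}n$. By~\eqref{eq:matching}, the sizes of the graphs
in the recursion sum to $2^{O(t)}n$.
\end{proof}

\section{Simulating Word Networks}\label{sec:sim}

In this section we build the reduction behind all our lower bounds. It has
three steps.
\begin{enumerate}
\item We show that lower bounds on the ranks of individual vertices can be
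  enforced (Lemma~\ref{lem:floors}).
\item We use them to force a decomposition to cut each of a family of paths
  once, and to decompose the remaining pieces separately
  (Lemma~\ref{lem:force}).
\item We design pieces that convert Boolean variables into lengths of paths and
  compare these lengths (Lemma~\ref{lem:sim}).
\end{enumerate}

\subsection{Floors}

\begin{definition}[Floors]
In a \emph{graph with floors}, every vertex $x$ has an integer $f(x)\ge0$. The
graph \emph{fits into} $\ell$ if it has a treedepth decomposition with
$\mathrm{depth}(x)\le\ell-f(x)$ for all~$x$. By Fact~\ref{f:rank}, this is the
same as having an $\ell$-ranking with $c(x)>f(x)$ for all~$x$.
\end{definition}

\begin{lemma}\label{lem:floors}
Let $G$ be a graph with floors and let $h\ge1$ be an integer. By adding at most
$h2^{f(x)/h}$ vertices for each vertex~$x$, one can construct a graph $G^+$
such that $\td(G^+)\le t$ if and only if $G$ fits into~$t$. A path
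decomposition of $G$ extends to one of $G^+$ whose width is larger by at
most~$3h$.
\end{lemma}
\begin{proof}
Write $f(x)=ah+b$ with $0\le b<h$. Let $Q_x$ consist of a sequence of $2^a-1$
cliques of size~$h$, consecutive ones completely joined, together with $b$
universal vertices. Repeated halving shows $\td(Q_x)\le f(x)$. Conversely, in
any decomposition of~$Q_x$, the deepest vertices of the cliques form a path of
$Q_x$, so $a$ of them form a chain by Fact~\ref{f:path}. Their cliques and the
universal vertices form a chain of size $f(x)$. Thus $\td(Q_x)=f(x)$.

Obtain $G^+$ by joining each $x$ to all of~$Q_x$. If $G$ fits into~$t$, hang an
optimal decomposition of $Q_x$ below~$x$. Conversely, take a decomposition of
$G^+$ of height at most~$t$. If the top vertex $y$ of the connected set
$V(Q_x)\cup\{x\}$ is not~$x$, exchange $x$ and~$y$. This is again a
decomposition, because $x$ moves up its root path and $N[y]\subseteq N[x]$.
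Afterwards every $Q_x$ lies below~$x$, so $x$ has depth at most $t-f(x)$. Now
restrict the ancestor order to $V(G)$.

Finally, $Q_x$ has a path decomposition with bags of size at most~$3h$. Insert
it after a bag containing~$x$, adding that bag to all the new ones.
\end{proof}

\subsection{Wirings}

\begin{definition}[Wiring]
A \emph{wiring} over a loopless multigraph $H$ is a graph with floors of the
following form. Each node $v$ of $H$ has a graph~$K_v$, its \emph{body}, and an
integer $\ell_v\ge0$, its \emph{capacity}. Each edge $e=uv$ has a path~$W_e$,
its \emph{wire}, with one end in $K_u$, the other end in $K_v$, and no inner
vertex in a body. The ends are called \emph{ports}. The bodies are pairwise
disjoint, and so are the wires.

A \emph{cut} selects one vertex $z_e$ of every wire. Deleting $z_e$ leaves two
possibly empty \emph{tails}, one at $u$ and one at~$v$. The \emph{piece} $D_v$
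is induced by the undeleted vertices of $K_v$ and the tails at~$v$. The cut is
\emph{feasible} if every $D_v$ fits into~$\ell_v$.
\end{definition}

\begin{definition}[Anchor]
A \emph{$\Delta$-anchor} at $v$ is a sequence of new cliques $B_1,\dots,B_m$,
its \emph{blocks}, each of size between $\Delta+1$ and $2\Delta+1$. Consecutive
blocks are completely joined, and $B_m$ is completely joined to~$K_v$.
\end{definition}

\begin{lemma}\label{lem:force}
Consider a wiring over $H$ with all capacities and floors at most~$\ell$. Let
$F$ be a treedepth decomposition of $H$ of height at most~$d$ in which every
node has at most $\Delta\ge1$ edges to its descendants, and let
$t\ge\ell+\Delta(d+4)$. In time polynomial in $t$ and the size of~$H$ one can
choose a $\Delta$-anchor at every node, with at most $t$ vertices and floors at
most~$t$, such that the resulting graph fits into $t$ if and only if the wiring
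has a feasible cut.
\end{lemma}
\begin{proof}
By Fact~\ref{f:nice} we may assume that $F$ is nice. Let $v$ have children
$v_1,v_2,\dots$, and let $E_{v,j}$ be the set of edges between $v$
and~$F_{v_j}$. These sets are nonempty, and their union $E_v$ has size at
most~$\Delta$. Put $a(v)=0$ for roots, and
\[
a(v_j)=a(v)+|E_{v,1}|+\dots+|E_{v,j}|,\qquad b(v)=a(v)+|E_v|.
\]
Then $b(v)\le\Delta d$. The anchor $A_v$ gets $t-\ell_v-b(v)\ge4\Delta$
vertices, divided into blocks of the permitted sizes. We choose the floors so
that, for the graph to fit into~$t$, the vertices of $B_i$ must have depth at
most
\begin{equation}\label{eq:deadline}
b(v)+|B_1|+\dots+|B_i|.
\end{equation}
For the last block this bound is $t-\ell_v$.

\paragraph{From a cut to a decomposition.}
Given a feasible cut, we build a tree $T(v)$ for each node~$v$. It starts with
a path that lists the vertices $z_e$ for $e\in E_{v,1},E_{v,2},\dots$ in this
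order, followed by $A_v$ block by block. We hang $T(v_j)$ below the last $z_e$
with $e\in E_{v,j}$. Below the end of the path we hang a decomposition showing
that $D_v$ fits into~$\ell_v$. Take the trees of the roots of~$F$.

In this forest $T(v)$ starts at depth $a(v)+1$. So the anchors
satisfy~\eqref{eq:deadline}, and $D_v$ hangs below depth $t-\ell_v$. Each $z_e$
has depth at most $\Delta d\le t-\ell$. Thus all floors are respected. Let
$Z_v$ be the set of the $z_e$ with $e$ incident to~$v$. Then $Z_v\cup A_v$ is a
chain above all of~$D_v$. Every edge of the graph lies within some
$Z_v\cup A_v\cup V(D_v)$, so the forest is a treedepth decomposition.

\paragraph{From a decomposition to a cut.}
Fix a decomposition showing that the graph fits into~$t$. Let $x_v$ be a
deepest vertex of~$A_v$ and let $R_v$ be its root path. Let $S_v$ be the union
of the anchors of the nodes of $F_v$ and the wires between these nodes. It is
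connected because $F$ is nice. Call $v$ \emph{deep} if all vertices of $S_v$
have depth greater than~$a(v)$.

\begin{claim}
If $v$ is deep, then $x_v$ has depth $t-\ell_v$ and is comparable with all
of~$K_v$. The vertices of $R_v$ of depth greater than $a(v)$ are those of $A_v$
and exactly one vertex $z_e$ of each wire $W_e$ with $e\in E_v$.
\end{claim}

Let $B_1,\dots,B_m$ be the blocks of $A_v$ and put $B_{m+1}=V(K_v)$. We first
show that $x\in B_i$ and $y\in B_j$ are comparable whenever $i<j$. Take a
counterexample with $i$ least. By Fact~\ref{f:conn}, every $x$--$y$ path has an
inner vertex that is an ancestor of~$x$. So one of $B_{i+1},\dots,B_{j-1}$
consists entirely of ancestors of~$x$. By the choice of~$i$, the set
$B_1\cup\dots\cup B_i$ is a chain. Together with that block it forms a chain of
more than $|B_1|+\dots+|B_i|+\Delta$ vertices. Their depths are greater than
$a(v)$ and at most~\eqref{eq:deadline}. This is impossible, as
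$b(v)-a(v)\le\Delta$.

In particular $A_v\subseteq R_v$, and therefore
\[
\Delta(d+3)\le a(v)+|A_v|\le\mathrm{depth}(x_v)\le t-\ell_v=a(v)+|A_v|+|E_v|.
\]
Hence $R_v$ contains at most $|E_v|\le\Delta$ vertices of $S_v\setminus A_v$.
Suppose that $W_e$ avoids $R_v$ for some $e=vu\in E_v$. Every block of $A_u$
has a vertex outside~$R_v$. These vertices and $W_e$ form a connected set that
avoids $R_v$ and meets~$K_v$. By Fact~\ref{f:conn} it lies below~$x_v$, at
depths greater than $\Delta(d+3)$. But the first block of $A_u$ has depth at
most $b(u)+2\Delta+1\le\Delta(d+3)$, a contradiction. So $R_v$ meets each of
the $|E_v|$ wires. The displayed bound leaves room for nothing else, and the
claim follows.

The claim has a consequence for every node, deep or not:
\begin{equation}\label{eq:top}
S_v\text{ contains a vertex of depth at most }a(v)+1.
\end{equation}

We now show by induction down $F$ that every node $v$ is deep and that the
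first $a(v)$ vertices of $R_v$ are of the form~$z_e$. This is trivial for
roots. Assume it for~$v$, and let $e\in E_{v,j}$. The set $S_{v_j}$, together
with the part of $W_e$ beyond~$z_e$, is connected and contains a neighbor
of~$z_e$. By the claim it avoids~$R_v$. So it lies below~$z_e$,
and~\eqref{eq:top} shows that $z_e$ has depth at most $a(v_j)$. The vertices
$z_e$ with $e\in E_v$ have distinct depths greater than~$a(v)$. By induction
on~$j$, those with $e\in E_{v,j}$ therefore occupy exactly the $|E_{v,j}|$
depths ending at~$a(v_j)$. In particular $S_{v_j}$ lies below the vertex of
$R_v$ of depth~$a(v_j)$. This proves both assertions for~$v_j$.

The vertices $z_e$ thus form a cut. Each $R_v$ consists of $A_v$ and vertices
of the cut, so $D_v$ avoids it. Every component of $D_v$ meets~$K_v$, and so it
lies below $x_v$ by the claim and Fact~\ref{f:conn}. Since $x_v$ has depth
$t-\ell_v$, the piece $D_v$ fits into~$\ell_v$.
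\end{proof}

\subsection{Word Networks}

\begin{definition}[Word network]
A \emph{word network} of word length $r\ge2$ is a loopless directed multigraph
$N$ without isolated nodes, with a CNF formula $\varphi_v$ at every node. The
formulas have disjoint sets of variables. The variables of $\varphi_v$ are
divided into $r$ \emph{layers}, and every clause is nonempty and lies within
two consecutive layers. A \emph{word} of $v$ consists of one variable from each
layer. We read it as an integer, where layer $i$ has weight~$2^{i-1}$. Each arc
$uv$ names a word $x$ of $u$ and a word $y$ of~$v$, and demands $x\le y$. The
network is \emph{satisfiable} if some assignment satisfies all formulas and all
arcs.
\end{definition}

Throughout, the degrees of $N$ and the sizes of the layers are bounded by an
absolute constant, large enough for the two networks of
Section~\ref{sec:lower}. We may then assume that each layer meets $O(1)$
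clauses. The formula $\varphi_v$ can express any condition checked by an
automaton with $O(1)$ states that reads the words of $v$ layer by layer, with
transitions depending on the layer: store the state after step $i$ in
layer~$i$.

The next lemma has two versions. In the first, an arc contributes only one to
the width. In the second, the graph can be much smaller than~$2^t$.

\begin{lemma}\label{lem:sim}
There is an integer constant $C$ with the following property. Let a word
network $N$ be given with an ordering of cutwidth at most~$\gamma$ and a
treedepth decomposition of height at most~$d$. In each of the following cases
one can construct a graph~$G$, together with a path decomposition, such that
$\td(G)\le t$ if and only if $N$ is satisfiable.
\begin{itemize}
\item[(a)] If $t\ge r+C(d+\log r)$, the width is at most $\gamma+C$ and the
  time is $2^t(t|N|)^{O(1)}$.
\item[(b)] If $p,\mu,h$ are positive integers with $r=p\mu$, $h\le t$ and
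  $t\ge r+C(pd+\log r)$, the width is at most $C(\gamma+h)$ and the time is
  $2^{O(\mu+t/h)}(t|N|)^{O(1)}$.
\end{itemize}
\end{lemma}
\begin{proof}
In case (a) put $p=h=1$ and $\mu=r$. We construct a wiring over a
multigraph~$H$. Floors are zero unless stated otherwise, and the length of a
tail is its number of vertices.

\paragraph{Variables and clauses.}
Each variable gets a node of capacity~$1$. Every wire at this node is
\emph{short}, that is, it has two vertices, and it is labeled with a literal of
the variable. The body consists of the ports, two of which are adjacent if
their labels are opposite. A cut \emph{asserts} a short wire, and its literal,
if it deletes the port away from the variable. The piece of the variable fits
if and only if no two opposite literals are asserted.

A clause with $j$ literals gets a node of capacity $j-1$ and a short wire for
each literal. Its body is a clique on the $j$ ports. Its piece fits if and only
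if one of these wires is asserted.

\paragraph{Counters.}
A \emph{counter} with offset $o$ on literals $\lambda_1,\dots,\lambda_\mu$ has
nodes $g_1,\dots,g_\mu$. The node $g_i$ has capacity $o+i$, and its body is a
clique on its ports. It has a short wire labeled~$\lambda_i$, whose port at
$g_i$ has floor $o+i-1$. A wire with $2^i$ vertices, all of floor~$o$, leads
from $g_i$ to~$g_{i+1}$. For $i=\mu$ this is the \emph{output wire}, whose
other end is specified below.

Let $\beta_i=0$ if the short wire of $g_i$ is asserted and $\beta_i=1$
otherwise. Let $\tau_i$ be the length of the tail of the $i$th wire at the end
away from~$g_i$, and let $\tau_0=0$. The piece of $g_i$ contains a path with
$\tau_{i-1}+2^i-1-\tau_i$ vertices, whose depths must be at most~$i$. If
$\beta_i=1$, it also contains the port of the short wire, which must have
depth~$1$ and hence lie above this path. By Fact~\ref{f:path}, the piece fits
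if and only if $\tau_{i-1}+2^i-1-\tau_i\le2^{i-\beta_i}-1$, that is,
\[
\tau_i\ge\tau_{i-1}+\beta_i2^{i-1}.
\]
So the possible values of the \emph{output} $\tau_\mu$ are exactly the integers
from $\sum_i\beta_i2^{i-1}$ to $2^\mu-1$.

\paragraph{Arcs.}
Consider an arc that demands $x\le y$. Split the words into segments
$x_1,\dots,x_p$ and $y_1,\dots,y_p$ of $\mu$ bits, least significant first. For
each $j$ create two counters with offset $o_j=1+(j-1)\mu$, one on the negated
variables of~$x_j$ and one on the variables of~$y_j$. If all asserted literals
are true under an assignment, then the outputs are at least
\begin{equation}\label{eq:legs}
x_j\qquad\text{and}\qquad 2^\mu-1-y_j.
\end{equation}
If exactly the wires with true literals are asserted, these values and all
larger ones below $2^\mu$ can be attained.

In case (a) the two counters share one output wire, which joins their last
nodes. The outputs then sum to $2^r-1$. This is compatible with the
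bounds~\eqref{eq:legs} if and only if $x\le y$.

In case (b) the $2p$ output wires end at a new \emph{comparator} node of
capacity $r+1$. Its body is a star whose leaves are the ports and whose center
$q$ is a new vertex. Its piece is a tree formed by $q$ and $2p$ tails. We claim
that, with tails of the lengths~\eqref{eq:legs}, it fits if and only if
$x\le y$. Longer tails can only make fitting harder.

Let $P_j$ be the path formed by $q$ and the two tails of segment~$j$. It has
$2^\mu+x_j-y_j$ vertices. Let $j^*$ be the largest index with
$x_{j^*}\ne y_{j^*}$, or $j^*=0$ if $x=y$.

Suppose that $x\le y$. Reserve the ranks $o_j+1,\dots,o_j+\mu$ for segment~$j$.
For $j>j^*$, rank the two tails as if their ports were adjacent, so that they
form a path with $2^\mu-1$ vertices. If $j^*=0$, give $q$ rank~$1$. Otherwise
rank all of~$P_{j^*}$, which has fewer than $2^\mu$ vertices, with its reserved
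ranks, and for $j<j^*$ rank each tail separately. Any two vertices of equal
rank lie on the same $P_j$ and have a higher rank between them. So the piece
fits.

Suppose that $x>y$ and that the piece fits. The vertices of $P_j-q$ have depth
at most $(p-j+1)\mu$. We show for $j=p,\dots,j^*$ that the first $(p-j)\mu$
vertices of the root path of $q$ lie in tails of segments above~$j$. This is
trivial for $j=p$. If it holds for~$j$, then by Fact~\ref{f:conn} all of $P_j$
has depth greater than $(p-j)\mu$. As $P_j$ has at least $2^\mu$ vertices, it
contains a chain of size $\mu+1$. The deepest vertex of this chain can only
be~$q$, and the others fill the next $\mu$ depths on its root path. This
continues the induction. For $j=j^*$ it shows that $q$ is deeper than the rest
of~$P_{j^*}$, so the neighbors of $q$ on $P_{j^*}$ are comparable. Suppressing
$q$ thus leaves a path with at least $2^\mu$ vertices and treedepth at
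most~$\mu$. This contradicts Fact~\ref{f:path} and proves the claim.

It follows that the wiring has a feasible cut if and only if $N$ is
satisfiable. Given a satisfying assignment, assert exactly the wires with true
literals. Given a feasible cut, take any assignment that makes all asserted
literals true.

\paragraph{Decomposing $H$.}
The \emph{cluster} $H_v$ of a node $v$ of $N$ consists of the variable and
clause nodes of $\varphi_v$ and of the counters on words of~$v$. Put each
counter node into the layer of its variable, and each clause node into the
layer of one of its variables. Every layer then has $O(1)$ nodes, all of
bounded degree, and edges within the cluster join equal or consecutive layers.
Repeatedly removing the middle layer gives $\td(H_v)=O(\log r)$.

Let $O_v$ be the set of the $O(p)$ last nodes of the counters in~$H_v$. Only
these have edges that leave the cluster. In the decomposition of~$N$, replace
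each $v$ by a path through $O_v$ and hang a decomposition of $H_v-O_v$ below
it. Make the comparator of an arc a leaf below the lower of the paths of its
two ends. This is a decomposition of $H$ of height $O(pd+\log r)$. Comparators
are leaves and all other nodes have bounded degree. So for large $C$,
Lemma~\ref{lem:force} applies with $\Delta=O(1)$ and $\ell=r+O(1)$. Let $G_0$
be the resulting graph with floors.

\paragraph{Width and size.}
The \emph{gate} of an arc is, in case (a), one inner vertex of the shared wire.
In case (b) it consists of $q$ and the last block of the anchor of the
comparator. Deleting all gates splits $G_0$ into pairwise nonadjacent
graphs~$G_v$, one for each node $v$ of~$N$. Here $G_v$ contains the bodies,
anchors and wires of~$H_v$, including its output wires up to the gates, and we
assign the rest of a comparator's anchor to either end of its arc.

Each $G_v$ has pathwidth $O(1)$: keep the bodies of two consecutive layers in
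the bag, and traverse their anchors and wires one at a time. It is adjacent
only to the gates of the arcs at~$v$. Concatenate these path decompositions in
the given order of~$N$, and add each gate to all bags from those of its first
end to those of its second end. Every bag receives at most $\gamma+O(1)$ gates.
So the width is $\gamma+O(1)$ in case (a) and $O(\gamma)$ in case (b).

Finally let $G=G_0^+$ be given by Lemma~\ref{lem:floors}. This adds at most
$3h$ to the width. The graph $G_0$ has $2^\mu(t|N|)^{O(1)}$ vertices and floors
at most~$t$, which gives the time bound in~(b). In case (a), all but
$(t|N|)^{O(1)}$ of its vertices have floor~$1$, which gives the bound in~(a).
\end{proof}

\section{Lower Bounds}\label{sec:lower}

It remains to encode satisfiability in word networks of small cutwidth and
treedepth.

\subsection{The Coefficient of $t$}

\begin{theorem}\label{thm:seth}
There is a constant $C_0$ such that the following holds under SETH for all
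integers $\alpha\ge1$ and $w\ge C_0+\alpha$. No algorithm decides
$\td(G)\le t$ in time $O(2^{(w-C_0-\alpha)t}\cdot n^\alpha)$ on graphs given
with a path decomposition of width at most~$w$.
\end{theorem}
\begin{proof}
Let $C_0=C+3$ and $k=w-C-2\ge2$. Take a CNF formula with $\nu$ variables and
$m$ clauses. Split the variables into $k$ groups of size at most
$\rho=\lceil\nu/k\rceil$, and let $r=\rho+\lceil\log k\rceil$.

The network has nodes $(i,j)$ for $i\in[k]$ and $0\le j\le m+1$. Node $(i,j)$
has words $x_{i,j},y_{i,j},z_{i,j}$. It demands $x_{i,j}<2^\rho$, and we read
this word as an assignment to group~$i$. In the first row it also demands
$y_{1,j}=0$. The other conditions are as follows.
\begin{itemize}
\item Along each row there are arcs $x_{i,j}\le x_{i,j+1}$.
\item In the columns $j\le m$ there are arcs $y_{i+1,j}\le z_{i,j}$. In column
  $m+1$ there are arcs $z_{i,m+1}\le y_{i+1,m+1}$.
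\item In columns $0$ and $m+1$, every node demands $z=x+y$. One further arc
  demands $z_{k,m+1}\le z_{k,0}$.
\item In column $j\in[m]$, every node demands that $z=0$, or $y\neq0$, or $x$
  satisfies clause~$j$. Node $(k,j)$ also demands $z\ne0$.
\end{itemize}
All conditions at nodes are checked by automata with $O(1)$ states.

A satisfying assignment of the formula gives one of the network with constant
rows. Conversely, if the network is satisfied, then
\[
\sum_i x_{i,m+1}\le z_{k,m+1}\le z_{k,0}\le\sum_i x_{i,0}.
\]
The rows are nondecreasing, so they are constant and define a single
assignment. For $j\in[m]$, take the least $i$ with $z_{i,j}\ne0$. Then
$y_{i,j}=0$, so $x_{i,j}$ satisfies clause~$j$.

Listing the nodes column by column gives cutwidth at most $k+2$. Removing
column~$0$ and then repeatedly the middle column gives a treedepth
decomposition of height $O(k\log(m+1))$. For fixed~$k$,
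Lemma~\ref{lem:sim}(a) therefore yields an instance of width at most $w$ with
$t=\nu/k+O(\log(\nu m))$, in time and size $2^t(\nu m)^{O(1)}$. Since
$w-C_0=k-1$, the assumed algorithm would decide the formula in time
$2^{(k-1)t}(\nu m)^{O(1)}=2^{(1-1/k)\nu}(\nu m)^{O(1)}$. This contradicts SETH.
\end{proof}

\subsection{The Whole Range}

The decomposition of the grid above has height of order $k\log m$, which is too
large when $w$ is close to~$t$. We replace the grid by the Bene\v{s}
network~\cite{Ben64}. Let $\mathcal B_1$ be an edge between one input and one
output. The graph $\mathcal B_{2k}$ consists of two copies of~$\mathcal B_k$,
of $2k$ new inputs and of $2k$ new outputs. For $j\in[k]$, the new inputs $j$
and $j+k$ are adjacent to input $j$ of both copies, and likewise for the
outputs.

\begin{lemma}\label{lem:benes}
The graph $\mathcal B_k$ has maximum degree at most four, treedepth $O(k)$ and
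cutwidth $O(k)$. For every matching between its inputs and outputs, one can
find in polynomial time vertex-disjoint paths that join the matched pairs.
\end{lemma}
\begin{proof}
The degree bound is immediate. Take the $2k$ inputs and outputs first, and then
the two copies of $\mathcal B_{k/2}$ one after the other. This shows that
treedepth and cutwidth both satisfy $g(k)\le g(k/2)+O(k)$.

The routing argument is classical. In $\mathcal B_{2k}$, say that two matched
pairs conflict if their inputs or their outputs are congruent modulo~$k$. The
conflict graph is a union of two matchings and hence bipartite. Send its two
sides into different copies of $\mathcal B_k$ and use induction.
\end{proof}

\begin{theorem}\label{thm:eth}
There is a constant $\varepsilon_0>0$ with the following property. Let $w,s,t$
be integers with $1/\varepsilon_0\le w\le t$ and $\log t\le s\le t$. Given a
sparse formula with at most $\varepsilon_0\,t\min\{w,s\}$ clauses, one can
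construct in time $2^{O(s+t/w)}$ a graph $G$ and a path decomposition of width
at most~$w$, such that $\td(G)\le t$ if and only if the formula is satisfiable.
\end{theorem}
\begin{proof}
Let $\eta>0$ be a small constant. Put
\[
\mu=\lceil\eta s\rceil,\qquad p=\lceil\eta t/s\rceil,\qquad r=p\mu,\qquad
h=\lceil\eta w\rceil,
\]
and let $k\ge1$ be the least power of two with $k\ge\eta\min\{w,s\}$. Then
$\eta^2t\le r\le3\eta t+1$. The formula has at most three times as many
variables as clauses. If $\varepsilon_0$ is small enough in terms of~$\eta$, we
can therefore place the variables at the inputs of $\mathcal B_k$ and the
clauses at its outputs, with at most $r/3$ at each.

The occurrences of variables in clauses form a bipartite multigraph of maximum
degree at most $r$ between inputs and outputs. By K\H{o}nig's theorem it has a
proper edge coloring with colors in~$[r]$. Route each color class by
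Lemma~\ref{lem:benes}.

To obtain the network, attach to each input and output of $\mathcal B_k$ a path
with one node for every variable or clause placed there. Every edge of
$\mathcal B_k$ carries a word, and every attached path, including its input or
output, carries one word. Here each node involved holds a copy of the word, and
two opposite arcs force the copies at adjacent nodes to be equal. The nodes
make the following demands.
\begin{itemize}
\item A node on a route of color $i$ demands that the $i$th bits of the words
  of the two route edges at it agree. At an end of the route, the word of the
  attached path takes the place of the missing edge.
\item The node of a variable demands that the bits indexed by the colors of its
  occurrences agree.
\item The node of a clause demands that the bits indexed by the colors of its
  occurrences satisfy it.
\end{itemize}
Routes of the same color are disjoint. So the first condition says precisely
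that each occurrence has one truth value, which is seen both by its variable
and by its clause. Hence the network is satisfiable if and only if the formula
is.

The network has $t^{O(1)}$ nodes, cutwidth $\gamma=O(k)$ and treedepth
$d=O(k+\log r)$. Using $k\le2\eta\min\{w,s\}+1$ and $\log t\le s\le t$, we get
\[
r+C(pd+\log r)=O(\eta t+\log t),\qquad C(\gamma+h)=O(\eta w+1),
\]
with implied constants independent of~$\eta$. Choose first $\eta$ and then
$\varepsilon_0$ so small that these quantities are at most $t$ and~$w$.
Lemma~\ref{lem:sim}(b) now constructs $G$ in time
$2^{O(\mu+t/h)}t^{O(1)}=2^{O(s+t/w)}$.
\end{proof}

\begin{corollary}\label{cor:eth}
Under ETH there is an $\varepsilon>0$ such that \textsc{Treedepth} cannot be
solved
\begin{enumerate}
\item in time $O(2^{\varepsilon t^2}\cdot n^{\varepsilon t})$, or
\item for any sufficiently large fixed~$w$, in time
  $O(2^{\varepsilon wt}\cdot n^{\varepsilon w^2})$ on graphs given with a path
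  decomposition of width at most~$w$.
\end{enumerate}
\end{corollary}
\begin{proof}
Take a sparse formula with $m$ clauses, where $m$ is large. For the first
statement apply Theorem~\ref{thm:eth} with
$w=s=t=\lceil\sqrt{m/\varepsilon_0}\,\rceil$. The construction time, and
hence~$n$, is $2^{O(\sqrt m)}$. For the second statement take
$t=\lceil m/(\varepsilon_0w)\rceil$ and $s=\lceil t/w\rceil$, so that
$s\ge\max\{w,\log t\}$. The construction time and $n$ are $2^{O(m/w^2)}$. In
both cases the assumed algorithm would run in time $2^{O(\varepsilon m)}$. All
constants in these exponents are absolute, so this contradicts ETH for small
$\varepsilon$ and large~$w$.
\end{proof}

Theorem~\ref{thm:eth} also covers the cases between these two. Recursively
trying all roots solves \textsc{Treedepth} in time~$n^{O(t)}$. Together with
Theorem~\ref{thm:dp}, this gives time $2^{O(t\min\{w,\log n\})}\cdot n$ for
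$w\le t$. For every $s\ge t/w$ allowed in Theorem~\ref{thm:eth} we have
$\log n=O(s)$, so its instances encode formulas with
$\Omega(t\min\{w,\log n\})$ clauses, which matches this exponent.

\section{Conclusions and Further Research}

We have reduced the exponent in the running time of Reidl et al.\ from $4wt$ to
$(w+1)t$, up to lower-order terms, and shown that under SETH the coefficient of
$t$ cannot be lowered by more than a constant. Under ETH, the bounds
$2^{O(t^2)}\cdot n$ and $n^{O(w^2)}$ are optimal up to constant factors in the
exponents.

Two constants remain undetermined. We have not tried to optimize~$C_0$, and we
do not know whether the coefficient $1/4$ in Theorem~\ref{thm:fast} is best
possible. Our algorithms also use exponential space, and it would be
interesting to reach the same exponents in polynomial space, in the spirit
of~\cite{NPS22}.

Finally, our reductions distinguish only treedepth at most $t$ from treedepth
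at least $t+1$. They leave open the question, raised in~\cite{RRSS14}, whether
treedepth can be approximated within a constant factor in time
$2^{O(t)}\cdot n^{O(1)}$. Under ETH, such an approximation would be provably
faster than any exact algorithm.

\end{document}
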